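\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Fpbar}{\overline{\mathbb{F}}_p}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\shE}{\mathcal{E}}
\newcommand{\shG}{\mathcal{G}}
\newcommand{\shL}{\mathcal{L}}
\newcommand{\shM}{\mathcal{M}}
\newcommand{\shN}{\mathcal{N}}
\newcommand{\shP}{\mathcal{P}}
\newcommand{\shS}{\mathcal{S}}
\newcommand{\shV}{\mathcal{V}}
\newcommand{\shW}{\mathcal{W}}
\newcommand{\fom}{\mathfrak{m}}
\newcommand{\fop}{\mathfrak{p}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\length}{\lambda}
\newcommand{\hkf}{\varphi}
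\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Syz}{Syz}
\DeclareMathOperator{\tors}{tors}

\begin{document}

\title[Hilbert-Kunz functions]{Vector bundles on log canonical surface singularities and Hilbert-Kunz functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Hilbert-Kunz function of every primary ideal and every finitely generated module is a quasi-polynomial for the cone over an elliptic curve and, more generally, for every two-dimensional local ring with log canonical normalization, over any algebraically closed field of characteristic $p$. For $p$ odd this fails for the cone over every hyperelliptic curve of genus at least two, unless the field is algebraic over $\FF_p$.
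\end{abstract}

\maketitle

\section*{Introduction}

This paper determines the shape of the Hilbert-Kunz function of an arbitrary primary ideal, homogeneous or not, in the cone over an elliptic curve and in a much larger class of two-dimensional rings. Let $(A,\fom)$ be a Noetherian local ring of dimension two and characteristic $p$, let $I$ be $\fom$-primary and let $N$ be a finitely generated module. The Hilbert-Kunz function is
$$ \hkf_N(q)=\length(N/I^{[q]}N)\, ,\qquad q=p^e\, , $$
where $\length$ is the length. Monsky \cite{monsky} proved that $\hkf_N(q)=e_{HK}(I,N)q^2+O(q)$ for a real number $e_{HK}(I,N)$. We call $\hkf_N$ a \emph{quasi-polynomial} if
$$ \hkf_N(q)=e_{HK}(I,N)\,q^2+\beta(q)\,q+\gamma(q)\, , $$
where $e_{HK}(I,N)$ is rational and $\beta,\gamma$ are eventually periodic functions of $e$ with rational values.

For excellent normal rings with perfect residue field, Huneke, McDermott and Monsky \cite{hmm} obtained an expansion $\alpha q^2+\beta q+O(1)$ and suggested that the bounded term is eventually periodic. Most of the evidence concerns homogeneous ideals in graded rings. There the multiplicity is rational (\cite{brennerrational}, \cite{trivedi}), and for normal standard-graded rings over $\Fpbar$ the bounded term is eventually periodic (\cite{brennerfunction}). Over an arbitrary algebraically closed field, Brenner and Hein \cite[Theorem 4.4]{brennerhein} proved periodicity for homogeneous ideals in the section ring of an elliptic curve, extending \cite{fakhruddintrivedi}. Their proof applies Atiyah's classification to the syzygy bundle on the curve, so it needs both the ring and the ideal to be graded. Outside the graded case there are results for modules over $k[[x,y]]$ (\cite{contessa}) and for rings of finite Cohen-Macaulay type (\cite{seibert}).

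We replace the curve by the punctured spectrum, and the condition on the genus by a condition on the fundamental group of the punctured spectrum. In section 1 we show that if this group has finite rank, then every vector bundle splits into line bundles on a finite cover (Theorem \ref{splitting}). In section 2 we verify the condition for all log canonical surface singularities, with no restriction on $p$.

In sections 3 and 4 we turn the splitting into a statement about lengths. The main result is Theorem \ref{main}. \emph{Suppose that the residue field of $A$ is algebraically closed and that the two-dimensional components of the normalization of $\hat A$ have local fundamental groups of finite rank, for instance that they are log canonical. Then $\hkf_N$ is a quasi-polynomial for all $I$ and $N$.} The ring need not be graded, normal or reduced. If the residue field is algebraic over $\FF_p$, then no hypothesis on the singularity is needed.

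In section 5 we specialize to log canonical rings, to $F$-pure rings and to cones over curves of geometric genus at most one. In particular the form
$$ \hkf(q)=e_{HK}(I)\,q^2+\gamma(q) $$
found by Brenner and Hein holds for all primary ideals, both in the section ring and in the homogeneous coordinate ring of any elliptic curve $C\subset\PP^n$.

Section 6 shows that the bound on the genus is sharp. If $p$ is odd and the field is not algebraic over $\FF_p$, then the cone over \emph{every} curve of genus two, and over every hyperelliptic curve of higher genus, carries a homogeneous ideal and a graded module with a non-periodic bounded term (Theorem \ref{hyperelliptic}). We do not know whether this holds for all curves of genus at least three.

\section{Frobenius pull-backs on a punctured spectrum}

Throughout, $k$ is an algebraically closed field of characteristic $p$, $q=p^e$, and $F$ is the absolute Frobenius. A \emph{surface singularity} is a complete normal local $k$-domain $(R,\fom)$ of dimension two with residue field $k$; it may be regular. We write $U=U_R$ for its punctured spectrum. Vector bundles on $U$ correspond to maximal Cohen-Macaulay (MCM) $R$-modules.

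A \emph{cover} of $R$ is a finite extension $R\subseteq S$ of surface singularities, possibly inseparable. A bundle on $U$ \emph{splits} on $S$ if its pull-back to $U_S$ is a direct sum of line bundles. A bundle $\shE$ is \emph{periodic} if $F^{n*}\shE\cong\shE$ for some $n\geq1$. A profinite group has \emph{finite rank} if there is a number $h$ such that all subgroups of all its finite quotients are generated by $h$ elements. The least such $h$ is the rank; it is subadditive in extensions.

\begin{lemma}\label{periodic}
A periodic bundle becomes trivial on some cover. If the \'etale fundamental group $\pi_1(U)$ has finite rank, then for each $r$ there is one cover on which all periodic bundles of rank $r$ split.
\end{lemma}
\begin{proof}
A periodic bundle is associated to a continuous representation $\pi_1(U)\to\GL_r(k)$ with finite image $H$, see \cite[Proposition 4.1.1]{katz} or \cite{langestuhler}. This gives the first claim.

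Let $h$ be the rank of $\pi_1(U)$. A Sylow $p$-subgroup of $H$ is unipotent, so it has a series with at most $r$ elementary abelian quotients. Its order is therefore at most $p^{hr}$. By the theorem of Brauer and Feit \cite{brauerfeit}, $H$ has an abelian subgroup whose index is bounded in terms of $p$, $r$ and this order. The prime-to-$p$ part of this subgroup is diagonalizable, and its index is at most a number $j$ depending only on $p,r,h$. Since $\pi_1(U)$ is topologically finitely generated, it has only finitely many open subgroups of index at most $j$. Their intersection defines the required cover.
\end{proof}

We pass from periodic bundles to arbitrary ones by means of Hrushovski's theorem on graphs of Frobenius. This idea is due to Esnault and Mehta \cite{esnaultmehta} for projective varieties. The lifting of periodic points in the next lemma follows Fakhruddin \cite{fakhruddin}.

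\begin{lemma}\label{cycle}
Let $Z$ be a smooth irreducible $k$-variety, $Z_0\subseteq Z$ a dense open subset and $f:Z_0\to Z$ a dominant morphism with $df=0$. Then $f$ has a periodic orbit in $Z_0(k)$.
\end{lemma}
\begin{proof}
Spread the data out over a finitely generated subring $\Lambda\subset k$ so that the hypotheses hold on all geometric fibers. Consider a closed fiber, with Frobenius endomorphism $\Fr$. By Hrushovski's theorem (\cite{hrushovskifrobenius}, \cite[Theorem 0.1]{varshavsky}), an irreducible correspondence which dominates both factors meets the graph of $\Fr^j$ for $j\gg0$. So this fiber of $Z_0$ has a geometric point $z$ with $f(z)=\Fr^j(z)$. As $f$ commutes with $\Fr$, the orbit of $z$ stays in $Z_0$ and is periodic, say of period $s$.

The relative differential of $f^s$ vanishes, so the fixed point scheme of $f^s$ is \'etale over $\Lambda$. It is not empty, hence it dominates $\Spec\Lambda$ and has a $k$-point.
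\end{proof}

Fix an algebraically closed field $\Omega\supset k$ of infinite transcendence degree. For a field $L\supseteq k$ put $R_L=R\hat\otimes_kL$. This ring is normal, because $R\to R_L$ is a regular homomorphism.

\begin{lemma}\label{moduli}
Fix $r\geq1$ and a cover $S$ of $R$. There is a $k$-scheme $Y$ of finite type such that, compatibly for $L=k$ and $L=\Omega$, the set $Y(L)$ is the set of isomorphism classes of bundles of rank $r$ on $U_{R_L}$, and such that the following hold.
\begin{itemize}
\item[(i)] The graph of $\Phi:\shE\mapsto F^*\shE$ and the set of bundles which split on $S_L$ are the sets of $L$-points of constructible subsets of $Y\times Y$ and of $Y$. These subsets do not depend on $L$.
\item[(ii)] For every $z\in Y(\Omega)$ there is a finitely generated field extension $K$ of $k$ in $\Omega$ with $\Phi^e(z)\in Y(K^{p^e})$ for all $e\geq0$.
\end{itemize}
\end{lemma}
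\begin{proof}
A complete Cohen-Macaulay isolated singularity with perfect coefficient field has a power $\fom^\nu$ with two properties: it annihilates $\Ext^1(M,M')$ for all MCM modules $M,M'$, and $M/\fom^\nu M$ determines $M$ up to isomorphism. See \cite[Chapter 6]{yoshino} or \cite[Chapter 15]{leuschkewiegand}. Choose $\nu$ for both $R$ and $R_\Omega$, and choose parameters $x,y\in\fom^\nu$ of $R$. Put $P_L=L[[x,y]]$ and $P=P_k$, and let $b_1,\dots,b_d$ be a $P$-basis of $R$.

An MCM $R_L$-module $M$ of rank $r$ has a $P_L$-basis $m_1,\dots,m_{rd}$. It is thus given by matrices $B_1,\dots,B_d$ over $P_L$ which satisfy the multiplication table of the $b_l$. For $L\in\{k,\Omega\}$, two such tuples define isomorphic modules if and only if their reductions modulo $(x,y)$ are conjugate under $\GL_{rd}(L)$.

Multiplication by $x$ or by $y$ on $M$ factors through a free module. Hence $x^p,y^p$ annihilate the cokernel of the map from $F^*M$ to its reflexive hull (compare \cite[Lemma 1.8]{langer}), and $x,y$ do the same for $S_L\otimes M$. Consequently a module $M'$ of rank $r$ represents $\Phi(M)$ if and only if there is a map $F^*M\to M'$ whose image contains $(x^p,y^p)M'$. Likewise, $M$ splits on $S_L$ if and only if there are MCM $S_L$-modules $M_1,\dots,M_r$ of rank one and a map $S_L\otimes M\to\bigoplus M_j$ whose image contains $(x,y)\bigoplus M_j$.

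The module $F^*M$ has the generators $1\otimes m_i$ and the relations $b_l^p\otimes m_i=\sum_j(B_l)_{ji}^p\otimes m_j$. So each of these conditions says that a finite system of polynomial equations over $P$ is solvable in $P_L$. By the strong approximation theorem \cite{pfisterpopescu}, there is for each such system a number $\nu'$, valid for both fields $L$, such that every solution modulo $(x,y)^{\nu'}$ is congruent modulo $(x,y)$ to an exact solution. The solutions modulo $(x,y)^{\nu'}$ are the $L$-points of a $k$-scheme of finite type. By Chevalley's theorem the reductions of exact solutions form a constructible set defined over $k$.

In particular the reductions of the tuples $(B_l)$ form a constructible set which is stable under $\GL_{rd}$. By Rosenlicht's theorem \cite{rosenlicht} and Noetherian induction it is a finite disjoint union of stable subvarieties which have geometric quotients. Let $Y$ be the disjoint union of these quotients. This proves (i).

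For (ii), represent $z$ by a tuple over $P_\Omega$. Since $P\to P_\Omega$ is regular, Popescu's theorem \cite{popescu} shows that the tuple comes from a tuple over a smooth $P$-algebra $D$, via a map $D\to P_\Omega$. The induced map $D\to\Omega$ lands in a finitely generated field $K$, and it lifts to $D\to P_K$ by smoothness. We obtain a tuple over $P_K$ with the same reduction, so $z$ comes from a bundle on $U_{R_K}$. The $e$-th Frobenius of $R_K$ factors through the subring $R_{K^q}$. Hence $\Phi^e(z)$ is represented by a tuple over $P_{K^q}$.
\end{proof}

\begin{theorem}\label{splitting}
Let $R$ be a surface singularity. If $\pi_1(U)$ has finite rank, or if $k=\Fpbar$, then every vector bundle $\shE$ on $U$ splits on some cover.
\end{theorem}
\begin{proof}
The Frobenius is a cover, so it suffices to split some $F^{e*}\shE$. If $k=\Fpbar$, then $Y$, the graph of $\Phi$ and the point $\shE$ are defined over a finite field. The orbit of $\shE$ is then finite, and Lemma \ref{periodic} applies.

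Now let $\pi_1(U)$ have finite rank. Take the cover $S$ of Lemma \ref{periodic}, and let $\Sigma\subseteq Y$ be the constructible set of bundles which split on $S$. Suppose that the orbit of $\shE$ misses $\Sigma$. We will find a periodic bundle outside $\Sigma$, which is a contradiction.

The map $\Phi$ commutes with $\Aut(\Omega/k)$. So $\Phi(z)$ is purely inseparable over $k(z)$, and $\Phi$ acts on the points of the scheme $Y$ without raising their dimension. This action is continuous for the constructible topology, in which $Y$ is compact. The points whose orbits miss $\Sigma$ form a non-empty compact set $T_0$. Hence $T=\bigcap_e\Phi^e(T_0)$ is non-empty and compact, and $\Phi(T)=T$. Being compact, $T$ contains the generic points of its Zariski closure. So it has only finitely many points of maximal dimension. Each of them is the image of such a point, hence $\Phi$ permutes them.

We thus find an irreducible subvariety $Z\subseteq Y$, a generic point $z\in Z(\Omega)$ outside $\Sigma$ and a number $n\geq1$ such that $\Phi^n(z)$ is again generic in $Z$. Take $K\supseteq k(z)$ as in Lemma \ref{moduli} (ii). The elements of $K$ which are purely inseparable over $k(z)$ lie in $k(z)^{1/p^a}$ for some $a$. Let $e>a$ be a multiple of $n$. The $p^e$-th roots of the coordinates of $\Phi^e(z)$ are such elements, so the coordinates themselves lie in $k(z)^p$.

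Therefore $\Phi^e$ agrees on a dense open subset $Z_0\subseteq Z$ with a dominant morphism $f:Z_0\to Z$ satisfying $df=0$. After shrinking, $Z$ is smooth and disjoint from $\Sigma$. Lemma \ref{cycle} now gives a periodic bundle outside $\Sigma$.
\end{proof}

\section{The fundamental group of a log canonical singularity}

Let $X\to\Spec R$ be a resolution. Define rational numbers $b(E)$, for the exceptional curves $E$, by requiring that $K_X+\sum b(E)E$ has degree zero on every exceptional curve. The number $b(E)$ depends only on the valuation given by $E$. The singularity is \emph{log canonical} if $b(E)\leq1$ for all $X$ and $E$, and \emph{log terminal} if always $b(E)<1$. The usual definition also asks that the canonical class be torsion; we need this only in Corollary \ref{lccor}.

\begin{proposition}\label{lcrank}
If $R$ is log canonical, then $\pi_1(U)$ has finite rank.
\end{proposition}
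\begin{proof}
Let $U_S\to U$ be an \'etale Galois cover with group $G$. An exceptional curve $E'$ over $S$ lies above an exceptional curve $E$ over $R$. Let $\epsilon$ be the ramification index and $\delta$ the exponent of the different. The Hurwitz formula gives
$$ b(E')=\epsilon\, b(E)-\delta\, . $$
We have $\delta\geq\epsilon-1$, with equality only in the tame case. Hence $S$ is log canonical, and the inertia group of every $E'$ with $b(E')=1$ is cyclic.

Carvajal-Rojas and Yasuda \cite[Theorem B]{carvajalyasuda} proved that $\pi_1(U_S)$ is finite if $S$ is log terminal. So we may assume that no such $S$ is log terminal. The group $G$ acts on the minimal resolution of $S$ with simple normal crossings. By the classification of log canonical surface singularities, which holds in every characteristic (\cite[Section 3.3]{kollar}), there are two possibilities for the curves with $b=1$ on this resolution. Either there is just one and it is elliptic, or they form a chain or a cycle of rational curves, each of which meets the other exceptional curves in two, three or four points.

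The group $G$ permutes these curves through a subgroup of a dihedral group. The kernel acts on one of them, say $E'$, and the elements acting trivially form a cyclic group. The image in $\Aut(E')$ has a normal subgroup of index at most $24$ which consists either of translations of an elliptic curve or of automorphisms of $\PP^1$ fixing two given points. So the rank of $G$ is at most $2+1+4+2$.
\end{proof}

\section{Sections of the powers of a line bundle}

We describe next how the sections of $L^q$ vary with $e$ when $L$ is a line bundle on a punctured spectrum. As in the work of Cutkosky and Srinivas \cite{cutkoskysrinivas}, the variation is governed by the multiples of a point in a Picard group. For the first lemma we use the method of \cite{cgsz}.

\begin{lemma}\label{mordelllang}
Let $G$ be a semiabelian variety over $k$, let $g\in G(k)$ and let $Y\subseteq G$ be constructible. Then the set of all $e$ with $p^eg\in Y$ is eventually periodic.
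\end{lemma}
\begin{proof}
We may assume that $Y$ is closed and irreducible and that $Y\cap\ZZ g$ is dense in $Y$. Hrushovski's Mordell-Lang theorem \cite{hrushovskiml} then provides a semiabelian subvariety $G_0$, a homomorphism $h:G_0\to H$ to a semiabelian variety defined over a finite field, and a subvariety $Y_0\subseteq H$, such that $Y$ is a translate of $h^{-1}(Y_0)$. After translating $Y_0$ we have $Y=n_0g+h^{-1}(Y_0)$ with $n_0\in\ZZ$.

Let $m\ZZ$ be the set of $n$ with $ng\in G_0$. If $m=0$, there is at most one solution $e$. Otherwise choose $g_1\in H(k)$ with $mg_1=h(mg)$. Then $qg\in Y$ if and only if $q\equiv n_0 \bmod m$ and $qg_1\in Y_0+n_0g_1$. So we may assume that $G$ is defined over a finite field. Its Frobenius endomorphism $\Fr$ satisfies a monic integral polynomial with simple non-zero roots.

By the theorem of Moosa and Scanlon \cite[Theorem B]{moosascanlon}, $Y\cap\ZZ[\Fr]g$ is a finite union of sets
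$$ \Big\{\sum_{j=1}^s\Fr^{k_jn_j}(a_j)\ :\ n_j\geq0\Big\}+\Gamma_0\, , $$
with $a_j\in G(k)$, $k_j\geq0$ and a subgroup $\Gamma_0\subseteq\ZZ[\Fr]g$. Let $\Gamma$ be the $\ZZ[\Fr]$-module generated by $g$ and the $a_j$. We have to solve $p^eg=\sum_j\Fr^{k_jn_j}(a_j)$ in the finitely generated abelian group $\Gamma/\Gamma_0$.

The finite cyclic factors of this group impose conditions which are eventually periodic in each of $e,n_1,\dots,n_s$. The infinite ones impose linear equations with constant coefficients on $p^e$ and the numbers $\omega^{k_jn_j}$, where $\omega$ runs through the roots above. By Laurent's theorem \cite{laurent}, a subvariety of a complex torus meets a finitely generated subgroup in a finite union of cosets. So the solutions of these equations form a finite union of cosets in $\ZZ^{s+1}$. The set of all occurring $e$ is therefore definable in Presburger arithmetic, and hence eventually periodic.
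\end{proof}

We say that a statement holds \emph{piecewise} if, for some modulus, it holds for all large $e$ in each residue class. Auxiliary data may depend on the class. A function is \emph{quasi-linear} if it is piecewise of the form $\alpha q+\alpha'$ with $\alpha,\alpha'\in\QQ$.

A sequence $(d_e)$ in $k$ is \emph{regular} if piecewise $d_e=\psi(qg)$, where $g$ is a point of a semiabelian variety and $\psi$ is a regular function on a locally closed subset containing these points $qg$. Taking products of semiabelian varieties, we see that the regular sequences form a $k$-algebra. It contains $(\theta^q)$ for all $\theta\in k$. By Lemma \ref{mordelllang} the zero set of a regular sequence is eventually periodic.

Let $V=k[[t]]$ and $K=k((t))$, and let $v$ be the valuation of $\overline K$. A sequence in $\overline K$ is \emph{admissible} if it is piecewise a finite sum of terms $d_e\,b\,h^q$ with $(d_e)$ regular and $b,h\in\overline K$. The admissible sequences form a ring.

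\begin{lemma}\label{admissible}
\begin{itemize}
\item[(i)] If $\Theta$ is a square matrix over $K$ and $m\geq1$, then the entries of $\Theta^{\lfloor q/m\rfloor}$ are admissible.
\item[(ii)] Let $\Theta_e$ be matrices of a fixed size over $V$ with admissible entries. Then $\length(\tors\coker\Theta_e)$ is quasi-linear.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Choose $a$ such that $\Theta^{p^a}$ is diagonalizable over $\overline K$. Piecewise, the remainder $\rho$ of $q$ modulo $mp^a$ is constant, and
$$ \Theta^{\lfloor q/m\rfloor}=\Theta^{\lfloor\rho/m\rfloor}\,(\Theta^{p^a})^{(q-\rho)/mp^a}\, . $$
A non-zero eigenvalue $h^{mp^a}$ of $\Theta^{p^a}$ contributes the sequence $h^{-\rho}h^q$.

(ii) This length is the least valuation of a minor whose size is the rank of $\Theta_e$. So it is enough to show that an admissible sequence $(a_e)$ is piecewise zero or of valuation $\alpha q+\alpha'$.

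Every finite-dimensional $k$-subspace of $\overline K$ has a basis whose elements have distinct valuations. Since $h\mapsto h^q$ is additive, we can write $a_e=\sum_{i,j}d_{ij,e}\,b_i\,h_j^q$ with regular sequences $(d_{ij,e})$, distinct $v(b_i)$ and distinct $v(h_j)$. For large $q$ the numbers $v(b_i)+qv(h_j)$ are distinct, and their order does not depend on $q$. Piecewise, the set of pairs with $d_{ij,e}\neq0$ is constant. The claim follows.
\end{proof}

\begin{proposition}\label{sections}
Let $S$ be a surface singularity with parameters $c,t$, so that $S/cS$ is finite and free over $V$. Let $L$ be a line bundle on $U_S$ with maps $u_1,\dots,u_n:L\to\O$. Then the image of
$$ (u_1^q,\dots,u_n^q):H^0(U_S,L^q)\lra(S/cS)^n $$
is generated over $V$ by a fixed number of vectors with admissible coordinates.
\end{proposition}
\begin{proof}
Let $X\to\Spec S$ be a resolution with smooth exceptional curves $E_i$, at least one in number. Let $Z_0$ be an effective exceptional divisor with $Z_0.E_i<0$ for all $i$. We use two standard facts about a line bundle $\shM$ on $X$.

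(a) If $\shM.E_i\leq0$ for all $i$, then $H^0(X,\shM)=H^0(U_S,\shM)$. Indeed, a section with polar divisor $D'>0$ would give $0\leq\shM.D'+D'^2<0$.

(b) There is a constant $\kappa$ such that $H^1(X,\shM)=0$ whenever $\shM.E_i\geq\kappa$ for all $i$. Indeed, $\O_{Z_0}$ is filtered by line bundles on the $E_i$. So for suitable $\kappa$ we have $H^1(Z_0,\shM(-jZ_0))=0$ for all $j\geq0$, and the theorem on formal functions applies.

Extend $L$ to a line bundle $\shL$ on $X$ with $\shL.E_i\leq0$ for all $i$. Choose $m\geq1$ and an exceptional divisor $D$ such that $\shP=\shL^m(-D)$ has degree zero on all $E_i$. Write $q=ms+\rho$ with $0\leq\rho<m$; piecewise, $\rho$ is constant. Put
$$ \shM_q=\shL^q(-sD)=\shL^\rho\otimes\shP^s\, . $$
By (a) we have $H^0(U_S,L^q)=H^0(X,\shM_q)$.

Let $\Gamma$ be the non-exceptional part of the divisor of $c$ on $X$. It is finite over $V$, and $\O(\Gamma)$ is a lattice in the $K$-algebra $B=(S/cS)[1/t]$. As $\O(\Gamma)$ is semilocal, we can choose generators $\sigma$ of $\shL|_\Gamma$ and $h\in B^\times$ of $\O(-D)|_\Gamma$. They trivialize $\shP$ and all $\shM_q$ along $\Gamma$. Let $J_q\subseteq\O(\Gamma)$ be the image of $H^0(X,\shM_q)$. The module we want to describe is
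$$ J_q\cdot h^s\cdot(u_1(\sigma)^q,\dots,u_n(\sigma)^q)\subseteq B^n\, . $$
By Lemma \ref{admissible} (i) it suffices to find admissible generators of $J_q$.

The degrees of the $\shM_q$ are bounded. So by (b) there is a multiple $Z$ of $Z_0$ with $H^1(X,\shM_q(-\Gamma-Z))=0$ for all $q$. The divisors $\Gamma$ and $Z$ have no common component. Hence a section on $\Gamma+Z$ is a pair of sections on $\Gamma$ and on $Z$ which agree on the finite scheme $\Gamma\cap Z$. Thus $J_q$ is the preimage in $\O(\Gamma)$ of
$$ \overline J_q=\operatorname{im}\big(H^0(Z,\shM_q)\to\O(\Gamma\cap Z)\big)\, . $$

Choose a finite subscheme $W\subset Z$ containing $\Gamma\cap Z$ such that $H^0(\O_Z)\to H^0(\O_W)$ is injective. Extend the trivializations of $\shL$ and $\shP$ from $\Gamma\cap Z$ to $W$. Line bundles on the projective curve $Z$ with a trivialization along $W$ are represented by a smooth commutative group scheme, which carries a universal bundle. Its identity component $G$ consists of the bundles of degree zero on all $E_i$. See \cite[Sections 8.1, 8.3, 8.4 and 9.2]{blr}.

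For large $a$ the subgroup $G'=p^aG$ satisfies $pG'=G'$. It therefore contains no additive group and is semiabelian. Choose $g\in G'(k)$ with $mp^ag=p^a[\shP]$. On a residue class where $q$ is constant modulo $mp^a$ we get $[\shM_q]=\xi+qg$ with a fixed point $\xi$.

By generic flatness and base change, $\xi+G'$ is a finite union of locally closed subsets over each of which the image of $H^0(Z,-)$ in $\O(\Gamma\cap Z)$ is spanned by vectors depending regularly on the point. By Lemma \ref{mordelllang}, the subset containing $[\shM_q]$ is piecewise constant. So $\overline J_q$ is spanned by vectors whose coordinates are regular sequences. Lifting them $k$-linearly and adding generators of the kernel of $\O(\Gamma)\to\O(\Gamma\cap Z)$, we obtain admissible generators of $J_q$.
\end{proof}

\section{The Hilbert-Kunz function in dimension two}

Let $(A,\fom)$ be a two-dimensional Noetherian local ring of characteristic $p$ with residue field $k$. Let $\fop_1,\dots,\fop_l$ be the primes of $\hat A$ with $\dim\hat A/\fop_i=2$. The normalizations of the rings $\hat A/\fop_i$ are surface singularities, which we call the \emph{branches} of $A$. Generators $f_1,\dots,f_n$ of an $\fom$-primary ideal $I$ give an exact sequence of vector bundles
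$$ 0\lra\Syz(f_1,\dots,f_n)\lra\O^n\lra\O\lra0 $$
on the punctured spectrum of each branch.

\begin{lemma}\label{comparison}
Let $A$ be complete and reduced. Suppose that the syzygy bundle splits on a cover $S_i$ of the $i$-th branch, for every $i$. If two finitely generated modules $N$ and $N'$ have the same rank at every $\fop_i$, then $\hkf_N-\hkf_{N'}$ is quasi-linear.
\end{lemma}
\begin{proof}
A direct sum of suitably many copies of $N$ has the same ranks as a module $\bigoplus S_i^{a_i}$. So we may assume that $N'=\bigoplus S_i^{a_i}$.

Choose a map $N\to N'$ which is an isomorphism at every $\fop_i$. Its kernel is annihilated by some $c_0\in\fom\setminus\bigcup\fop_i$. By the Artin-Rees lemma the kernel meets $c_0^jN$ trivially for large $j$. With $T'=N/c_0^jN$ we get an exact sequence
$$ 0\lra N\lra N'\oplus T'\lra T\lra0\, , $$
in which $T$ and $T'$ are annihilated by some $c\in\fom\setminus\bigcup\fop_i$. Complete $c$ to a system of parameters $c,t$. Then $T$ and $T'$ are finite over $V=k[[t]]$.

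For a module $M$ let $\partial=(f_1^q,\dots,f_n^q):M^n\to M$ and $Z_q(M)=\ker\partial$. Let $D_q$ be the quotient of $T^n$ by the image of $Z_q(N')\oplus Z_q(T')$, and let $H_q$ be the kernel of $\partial:D_q\to T$. The snake lemma gives
$$ 0\to H_q\to N/I^{[q]}N\to(N'\oplus T')/I^{[q]}(N'\oplus T')\to T/I^{[q]}T\to0\, . $$
Writing $\ind=\length(\ker)-\length(\coker)$, we obtain
$$ \hkf_N(q)-\hkf_{N'}(q)=\ind(\partial:D_q\to T)+\hkf_{T'}(q)\, . $$

Denote images in $T$ and in $T^n$ by a bar. Let $C_q$ be the cokernel of
$$ Z_q(N')\oplus T'^n\lra T^n\oplus T'\, ,\qquad(z,u)\longmapsto(\bar z+\bar u,\partial u)\, , $$
and define $\psi_q:C_q\to T$ by $(w,u')\mapsto\partial w-\bar u'$. Then $D_q$ is a submodule of $C_q$ with quotient $T'/I^{[q]}T'$, and $\psi_q$ extends $\partial$. The index is additive under composition, so
$$ \hkf_N(q)-\hkf_{N'}(q)=\ind\psi_q=\length(\tors C_q)-\length(\tors T)-\length\big(\coker(C_q\to T/\tors T)\big)\, . $$
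Here torsion is taken over $V$.

Fix presentations of $T$ and $T'$ over $V$. If $f_i$ acts on the generators by a matrix $\Theta$, then $f_i^q$ acts by $\Theta^q$, which has admissible entries. The map $Z_q(N')\to T^n$ factors through $(N'/cN')^n$. If the syzygy bundle equals $\bigoplus_jL_j$ on $U_{S_i}$, then $Z_q(S_i)=\bigoplus_jH^0(U_{S_i},L_j^q)$. By Proposition \ref{sections} its image in $(S_i/cS_i)^n$ has admissible generators. So $C_q$ and the last cokernel are presented by matrices of fixed size with admissible entries. Lemma \ref{admissible} (ii) finishes the proof.
\end{proof}

\begin{theorem}\label{main}
Let $(A,\fom)$ be a two-dimensional Noetherian local ring of characteristic $p$. Assume one of the following.
\begin{itemize}
\item[(i)] The residue field is algebraically closed, and $\pi_1(U_R)$ has finite rank for every branch $R$ of $A$. The latter holds if all branches are log canonical.
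\item[(ii)] The residue field is algebraic over $\FF_p$.
\end{itemize}
Then for every $\fom$-primary ideal $I$ and every finitely generated module $N$ we have
$$ \length(N/I^{[q]}N)=e_{HK}(I,N)\,q^2+\beta(q)\,q+\gamma(q)\, , $$
where $e_{HK}(I,N)$ is rational and $\beta,\gamma$ are eventually periodic with rational values.
\end{theorem}
\begin{proof}
The log canonical case of (i) is Proposition \ref{lcrank}. Completing $A$, and extending the coefficient field to $\Fpbar$ in case (ii), does not change the lengths. So let $A$ be complete with residue field $k$. Then $\hkf_{F_*N}(q)=\hkf_N(pq)$. The nilradical annihilates $F^a_*N$ for large $a$, so we may assume that $A$ is reduced. By Theorem \ref{splitting} the hypothesis of Lemma \ref{comparison} holds.

As in \cite{monsky}, we compare $F_*N$ with $N^{\oplus p^2}$. These modules have the same ranks. Hence for large $e$
$$ \hkf_N(pq)-p^2\hkf_N(q)=\alpha(q)\,q+\alpha'(q) $$
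with periodic rational-valued functions $\alpha,\alpha'$ of $e$. The shift operator on periodic functions has only roots of unity as eigenvalues. So there are periodic rational-valued solutions of
$$ p\beta(pq)-p^2\beta(q)=\alpha(q)\, ,\qquad\gamma(pq)-p^2\gamma(q)=\alpha'(q)\, . $$
The rational number $(\hkf_N(q)-\beta(q)q-\gamma(q))/q^2$ is then independent of $q$ for large $q$. It remains to adjust finitely many values of $\gamma$.
\end{proof}

\begin{remark}
For homogeneous ideals on an elliptic curve, \cite{brennerhein} gives explicit coefficients in terms of the syzygy bundle. Our proof gives no such formula and no bound for the period.
\end{remark}

\section{Elliptic cones and $F$-pure rings}

For normal rings the linear term in Theorem \ref{main} simplifies, and we get the shape suggested in \cite{hmm}.

\begin{corollary}\label{lccor}
Let $R$ be a $\QQ$-Gorenstein log canonical surface singularity and let $I$ be $\fom$-primary. Then $\hkf_N(q)=e_{HK}(I,N)q^2+\beta q+\gamma(q)$ for every finitely generated module $N$, with rational constants $e_{HK}(I,N)$, $\beta$ and an eventually periodic function $\gamma$. For $N=R$ we have $\beta=0$.
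\end{corollary}
\begin{proof}
By \cite[Theorem 1]{hmm} we have $\hkf_N(q)=\alpha q^2+\beta q+O(1)$ with real constants. Kurano \cite{kurano} showed that $\beta=0$ for $N=R$ if the canonical class is torsion. Compare this with Theorem \ref{main}.
\end{proof}

\begin{corollary}\label{cones}
Let $A$ be the homogeneous coordinate ring of a projective curve over $k$ whose irreducible components have geometric genus at most one. Then $\hkf_N$ is a quasi-polynomial for every $A_+$-primary ideal $I$ and every finitely generated module $N$, graded or not.

If $A$ is the homogeneous coordinate ring or the section ring of an elliptic curve $C\subset\PP^n$, then for every $A_+$-primary ideal
$$ \length(A/I^{[q]})=e_{HK}(I)\,q^2+\gamma(q)\, , $$
with $e_{HK}(I)$ rational and $\gamma$ eventually periodic.
\end{corollary}
\begin{proof}
The branches at the vertex are the completed section rings of the normalized components. Such a cone is resolved by a single smooth curve $E$. If $E$ has genus $g$ and $E^2=-\delta$, then $b(E)=1+(2g-2)/\delta$. So the branches are log canonical.

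The section ring of an elliptic curve is Gorenstein, and Corollary \ref{lccor} applies to it. The homogeneous coordinate ring has finite colength in the section ring. By the snake lemma their Hilbert-Kunz functions differ by a bounded function, so the linear term vanishes here too.
\end{proof}

\begin{corollary}
Let $A$ be a two-dimensional $F$-pure local ring with residue field $k$. Then $\hkf_N$ is a quasi-polynomial for all $I$ and $N$.
\end{corollary}
\begin{proof}
The completion is Frobenius split, and a splitting induces splittings of the branches \cite[Section 1.2]{brionkumar}. These are log canonical by the usual argument (compare \cite{harawatanabe}). On a resolution $X$ a splitting defines a divisor $D\sim(1-p)K_X$. It is effective outside the exceptional locus, and its coefficients are at most $p-1$ because the splitting maps $1$ to $1$. The negativity lemma gives $\sum b(E)E\leq D/(p-1)$.
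\end{proof}

\section{Hyperelliptic curves}

We finally show that Corollary \ref{cones} does not extend to genus two. We construct a non-periodic sequence on one auxiliary curve $C_0$ and transport it to all hyperelliptic curves. For an earlier example of a family of bundles preserved by Frobenius see \cite{laszlo}.

Fix a power $Q\geq4$ of $p$, put $n=Q+1$, and choose distinct $s_1,\dots,s_4\in\FF_Q$. Let $C_0\to\PP^1$ be the $\mu_n^4$-cover given by $u_i^n=x-s_i$ for $1\leq i\leq4$. It is branched over $s_1,\dots,s_4,\infty$ with ramification index $n$. Write $\operatorname{div}(u_i)=D_i-D_\infty$. The functions $1,u_1,\dots,u_4$ embed $C_0$ as a smooth complete intersection in $\PP^4$. Hence $H^0(\O(mD_\infty))$ consists of the polynomials of degree at most $m$ in the $u_i$.

The transport rests on the unramified correspondences of Bogomolov and Tschinkel \cite{bogomolovtschinkel}. We give a version of their argument which controls the degree.

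\begin{lemma}\label{correspondence}
Let $p$ be odd and let $C$ be a hyperelliptic curve of genus at least two over $k$. Then there are a connected \'etale cover $\pi:C'\to C$ and a morphism $f:C'\to C_0$ of degree prime to $p$.
\end{lemma}
\begin{proof}
A marking of a smooth projective curve $Y$ assigns to each point $y$ a positive integer $\mu(y)$ prime to $p$, almost always $1$. Call $(Y,\mu)$ reachable if some connected \'etale cover $C'$ of $C$ has a morphism to $Y$ of degree prime to $p$ whose ramification indices over each $y$ are divisible by $\mu(y)$. Let $g:Y'\to Y$ be finite and separable, with ramification indices $\epsilon(y)$. We have two rules.

(a) Suppose that $p\nmid\deg g$ and that $\mu(g(y))$ divides $\epsilon(y)\mu'(y)$ for all $y$. If $(Y',\mu')$ is reachable, then so is $(Y,\mu)$. This is clear.

(b) Suppose that $\epsilon(y)\mu'(y)$ divides $\mu(g(y))$ for all $y$. If $(Y,\mu)$ is reachable, then so is $(Y',\mu')$. Indeed, the normalization of $C'\times_YY'$ is \'etale over $C'$ by Abhyankar's lemma, and one of its components has degree prime to $p$ over $Y'$.

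Applying (b) to the isogenies $1-\Fr^j$ and (a) to $E\to E/\pm1$, we get a third rule.

(c) If an elliptic curve $E$ defined over $\Fpbar$ is reachable with its origin marked by $m$, then $\PP^1$ is reachable with any finite subset of $\PP^1(\Fpbar)$ marked by $m$.

By assumption $\PP^1$ is reachable with six points marked by $2$. Let $E$ be the double cover branched over four of them. By (b) it is reachable with one point marked by $2$, which we take as the origin. By (b) for multiplication by $4$ and by (a), the line $E/\pm1$ is reachable with the six images of the points of order $4$ marked by $2$. These are the fixed points of the three involutions in the four-group $E[2]$ acting on this line. So they are $0,\infty,\pm1,\pm\sqrt{-1}$ in a suitable coordinate. Starting again with these six points, we obtain an $E$ defined over $\Fpbar$.

By (c), $\PP^1$ is reachable with the $4n$-th roots of unity marked by $2$. By (a) for $x\mapsto x^{4n}$, it is reachable with $0,1,\infty$ marked by $4n,2,4$. The elliptic curve $y^4=x(x-1)^2$ has ramification indices $4,2,4$ over these points. By (b) it is reachable with one point marked by $n$. By (c), $\PP^1$ is reachable with $s_1,\dots,s_4,\infty$ marked by $n$. Now apply (b) to $C_0\to\PP^1$.
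\end{proof}

For $\theta\in k\setminus\{s_1,\dots,s_4\}$ put $(t_1,\dots,t_4)=(s_1,s_2,s_3,\theta)$. Let $v_i=(1,t_i)\in k^2$, and let $l_i(\alpha,\alpha')=\alpha'-t_i\alpha$, a linear form vanishing on $v_i$. Define a bundle $\shE_\theta$ of rank two and degree zero on $C_0$ by
$$ 0\lra\shE_\theta\lra\O(2D_\infty)^2\stackrel{(l_i)}{\lra}\bigoplus_{i=1}^4\O_{D_i}\lra0\, . $$
For a permutation $(a,b,c,d)$ of $(1,2,3,4)$ let $\eta_{abcd}(\theta)\in H^1(\shE_\theta)$ be the coboundary of the section $u_a^2u_c/u_b$ of $\O_{D_d}$. Put $\eta_1=\eta_{2341}$, $\eta_2=\eta_{1342}$ and $\eta_3=\eta_{1243}$. For $z\in k^3$ let
$$ 0\lra\shE_\theta\lra\shW(\theta,z)\lra\O\lra0 $$
be the extension with class $\sum z_d\eta_d(\theta)$. These bundles form an algebraic family.

\begin{lemma}\label{dynamics}
Let $\Psi$ denote the pull-back by the $Q$-th power Frobenius. There are constants $\epsilon_1,\epsilon_2,\epsilon_3\in\FF_Q^\times$ such that, with $y_d=\epsilon_d(\theta-s_d)$,
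$$ \Psi^2\shW(\theta,z)\cong\shW\big(\theta^{Q^2},(y_1z_1)^{Q^2},(y_2z_2)^{Q^2},(y_3z_3)^{Q^2}\big)\, . $$
\end{lemma}
\begin{proof}
In this proof $t_i,v_i,l_i$ refer to the parameter $\theta^Q$. Then $\Psi\shE_\theta$ consists of the sections $v$ of $\O(2QD_\infty)^2$ for which $l_i(v)$ vanishes on $QD_i$ for all $i$. Put $\kappa_i=\prod_{j\neq i}(t_i-t_j)^{-1}$ and
$$ M(v)=\sum_{i=1}^4\frac{\kappa_i\,l_i(v)}{x-s_i}\,v_i\, ,\qquad\tau=u_1u_2u_3u_4\,M\, . $$
Since $\sum\kappa_it_i^j=0$ for $j=0,1,2$, we have $M=O(x^{-2})$ at infinity. For $v$ in $\Psi\shE_\theta$, the pole order of $\tau(v)$ along $D_\infty$ is therefore at most $4-2n+2Q=2$. Along $D_i$ the vector $\tau(v)$ is regular, and it is a multiple of $v_i$ modulo $u_i$. So $\tau$ maps $\Psi\shE_\theta$ to $\shE_{\theta^Q}$. The residue of $\det M$ at $x=s_4$ is
$$ \kappa_4\sum_{j\leq3}\frac{\kappa_j(t_4-t_j)^2}{s_4-s_j}=\frac{\kappa_4\,(s_4-t_4)}{\prod_{j\leq3}(s_4-s_j)}\neq0\, . $$
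Both bundles have degree zero, hence $\tau$ is an isomorphism.

We represent cohomology classes by principal parts. Let $w=(0,1)$, so that $l_i(w)=1$. The class $\eta_{abcd}(\theta)$ has the principal part $(u_a^2u_c/u_b)\,w$ along $D_d$. Its image under $\tau\Psi$ has the principal part
$$ g\,\frac{(x-s_a)^2(x-s_c)}{x-s_b}\,M(w)\, ,\qquad\text{where }g=u_b^2u_d/u_a\, . $$
As $g$ vanishes on $D_d$, this equals $\kappa_d\,g\,v_d/(x-s_d)$ modulo $\shE_{\theta^Q}$, up to a constant in $\FF_Q^\times$.

The rational section $g\,v_d\,(x-s_a)/(x-s_d)$ of $\shE_{\theta^Q}$ is regular outside $D_c$ and $D_d$. Along $D_c$ its principal part is $(t_d-t_c)\,g\,w$, again up to a constant in $\FF_Q^\times$. Hence
$$ \tau\Psi\big(\eta_{abcd}(\theta)\big)=\frac{\epsilon_{abcd}}{(t_d-t_a)(t_d-t_b)}\,\eta_{badc}(\theta^Q) $$
with $\epsilon_{abcd}\in\FF_Q^\times$ independent of $\theta$. Apply this twice, with $c=4$. Up to a constant in $\FF_Q^\times$, the class $\eta_d(\theta)$ is mapped to $((\theta-s_a)(\theta-s_b))^{-Q^2}\eta_d(\theta^{Q^2})$. Finally, multiplying an extension class by the scalar $\prod_{i\leq3}(\theta-s_i)^{Q^2}$ does not change the bundle.
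\end{proof}

\begin{lemma}\label{detection}
For every linear subspace $H\subseteq k^3$ there is a vector bundle $\shG_H$ on $C_0$ such that $\dim\Hom(\shW(\theta,z),\shG_H)-h^0(\shG_H)$ equals $1$ for $z\in H$ and $0$ otherwise.
\end{lemma}
\begin{proof}
Let $\shG$ be the kernel of $(l_1,l_2,l_3):\O(2D_\infty)^2\to\bigoplus_{i\leq3}\O_{D_i}$. It does not depend on $\theta$. We claim that the inclusion $\iota:\shE_\theta\to\shG$ spans $\Hom(\shE_\theta,\shG)$.

A homomorphism is a matrix with entries in $H^0(\O(D_1+\dots+D_4))$. This space is spanned by the monomials $u^m$ with $m_i\geq-1$ and $\sum m_i\leq0$. Since $n\geq5$, they have distinct characters under $\mu_n^4$. So it suffices to consider homomorphisms $u^mB$ with a constant matrix $B\neq0$. If $m=0$, then $B$ preserves the lines $kv_1,kv_2,kv_3$ and is a scalar. If $m\neq0$, then $m_i=-1$ for some $i$, which forces $Bv_i=0$. Thus $B$ has rank one, $i$ is unique, and at most one exponent is positive. For each $j\leq3$ with $m_j\leq0$ the image of $B$ must be $kv_j$. There are at least two such $j$, a contradiction.

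This proves the claim. Since $\shG$ has the section $u_1u_2v_3$, it also follows that $\Hom(\shE_\theta,\O)=0$.

The classes $\iota(\eta_d)\in H^1(\shG)$ do not depend on $\theta$. They are linearly independent, because the character of $u_a^2u_4/u_b$ does not occur in $H^0(\O(2D_\infty))$. So they identify $H$ with a subspace of $H^1(\shG)$. Let $0\to\shG\to\shG_H\to H\otimes\O\to0$ be the corresponding extension. The kernel of $H^1(\shG)\to H^1(\shG_H)$ is $H$, and $\Hom(\shE_\theta,\shG_H)=k\iota$. The lemma follows from the exact sequence
$$ 0\lra H^0(\shG_H)\lra\Hom(\shW(\theta,z),\shG_H)\lra k\iota\lra H^1(\shG_H)\, . \qedhere $$
\end{proof}

\begin{theorem}\label{hyperelliptic}
Let $p$ be odd and $k\neq\Fpbar$. Let $C$ be a hyperelliptic curve of genus at least two over $k$, let $\O(1)$ be any ample line bundle on $C$, and put $R=\bigoplus_{m\geq0}\Gamma(C,\O(m))$. Then there are a homogeneous $R_+$-primary ideal $I$ and a graded maximal Cohen-Macaulay module $N$ such that
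$$ \length(N/I^{[q]}N)=e_{HK}(I,N)\,q^2+\gamma(q)\, , $$
where $\gamma$ is bounded but not eventually periodic.
\end{theorem}
\begin{proof}
Let $Y$ be the variety of pairs $\xi=(\theta,z)$, and let $\Theta:Y\to Y$ be the morphism describing $\Psi^2$ in Lemma \ref{dynamics}. Choose $\theta$ transcendental over $\FF_p$. The orbit of $\xi_0=(\theta,1,1,1)$ consists of the points
$$ \xi_j=\big(\theta^{Q^{2j}},\,y_1^{jQ^{2j}},\,y_2^{jQ^{2j}},\,y_3^{jQ^{2j}}\big)\, . $$
Choose $c_d\in\FF_Q^\times$ with $\sum c_dy_d=0$. Let $H$ be the plane $\sum c_dz_d=0$, and let $Y_H\subset Y$ be the locus $z\in H$. Then $\xi_j\in Y_H$ if and only if $\sum c_dy_d^j=0$. As in Lech's example \cite{lech}, this holds whenever $j$ is a power of $Q$. It does not hold on any infinite arithmetic progression, by the Vandermonde determinant, since the quotients of distinct $y_d$ are transcendental.

Take $\pi$ and $f$ from Lemma \ref{correspondence} and put
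$$ \shV_\xi=\pi_*f^*\shW(\xi)^\vee\, ,\qquad\shS_\xi=\shV_\xi\oplus\shV_\xi^\vee\, ,\qquad\shN=\pi_*f^*\shG_H\, . $$
Since $\pi$ is \'etale, $\Psi^{2j}\shS_{\xi_0}\cong\shS_{\xi_j}$. So the Frobenius pull-backs of $\shS=\shS_{\xi_0}$ form a bounded family.

The bundle $\shS$ has trivial determinant; let $r$ be its rank. For large $b$ the bundle $\shS^\vee(b)$ is generated by $r+1$ sections. This gives an exact sequence
$$ 0\lra\shS\lra\O(b)^{r+1}\lra\O((r+1)b)\lra0\, . $$
Let $I$ be generated by the $r+1$ forms in the second map, and let $N=\bigoplus_m\Gamma(C,\shN(m))$. Then
$$ \hkf_N(q)=\sum_m\Big(h^0(\shN(m+(r+1)bq))-(r+1)h^0(\shN(m+bq))+h^0(F^{e*}\shS\otimes\shN(m))\Big)\, . $$
By boundedness there is an $m_0\geq0$ such that, for all $e$, the bundle $F^{e*}\shS\otimes\shN(m)$ has no $H^0$ for $m<-m_0$ and no $H^1$ for $m>m_0$. Summing by Riemann-Roch, the terms linear in $q$ cancel, and we get
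$$ \hkf_N(q)=e_{HK}(I,N)\,q^2+\text{const}+\sum_{|m|\leq m_0}h^0(F^{e*}\shS\otimes\shN(m))\, . $$
For $q=Q^{2j}$ the last sum is $\sigma(\xi_j)$, where $\sigma(\xi)=\sum_{|m|\leq m_0}h^0(\shS_\xi\otimes\shN(m))$.

We have $h^0(\shV_\xi\otimes\shN)=\dim\Hom(\shW(\xi),f_*\pi^*\shN)$. The bundle $\shG_H$ is a direct summand of $f_*\pi^*\shN$, because $\pi$ is \'etale and $p\nmid\deg f$. Hence $\sigma=\sigma_1+\sigma_2$ with upper semicontinuous functions on $Y$, where $\sigma_1(\xi)=\dim\Hom(\shW(\xi),\shG_H)$.

Suppose that $\sigma(\xi_j)$ is eventually periodic, with period $l$. Choose a residue class modulo $l$ which contains infinitely many $j$ with $\xi_j\in Y_H$. Consider the points $\xi_j$ with $j\geq j_0$ in this class. For large $j_0$ the function $\sigma$ is constant on them, and their closure $Z$ does not depend on $j_0$. Then $\Theta^l(Z)$ is dense in $Z$, so some power of $\Theta^l$ maps every irreducible component of $Z$ into itself.

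Let $Z_1$ be a component containing one of these points which lies in $Y_H$. Our points which lie in $Z_1$ are dense in it, so $\sigma$ takes at all of them its generic value on $Z_1$. By semicontinuity the same is true for $\sigma_1$. Lemma \ref{detection} now gives $Z_1\subseteq Y_H$. Thus $\xi_j\in Y_H$ for all $j$ in an infinite arithmetic progression, a contradiction.
\end{proof}

\begin{corollary}
Let $p$ be odd and let $R$ be a section ring of a smooth projective curve of genus $g$ over $k$ which is a double cover of $\PP^1$. The Hilbert-Kunz functions of all $R_+$-primary ideals and all finitely generated modules are quasi-polynomials if and only if $g\leq1$ or $k=\Fpbar$.
\end{corollary}
\begin{proof}
Combine Theorem \ref{main} and Theorem \ref{hyperelliptic}.
\end{proof}

\begin{remark}
Only Lemma \ref{correspondence} uses that $p$ is odd. So the conclusion of Theorem \ref{hyperelliptic} holds for $C=C_0$ in every characteristic, and the condition on the fundamental group cannot be dropped from Theorem \ref{main} (i) for any $p$. We have not decided whether this condition is necessary for every surface singularity over a field $k\neq\Fpbar$.
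\end{remark}

\begin{thebibliography}{99}

\bibitem{bogomolovtschinkel} F. Bogomolov and Y. Tschinkel. Unramified correspondences. \emph{Contemp. Math.} 300 (2002), 17--25.

\bibitem{blr} S. Bosch, W. L\"utkebohmert and M. Raynaud. \emph{N\'eron Models}. Springer, 1990.

\bibitem{brauerfeit} R. Brauer and W. Feit. An analogue of Jordan's theorem in characteristic $p$. \emph{Ann. of Math.} 84 (1966), 119--131.

\bibitem{brennerrational} H. Brenner. The rationality of the Hilbert-Kunz multiplicity in graded dimension two. \emph{Math. Ann.} 334 (2006), 91--110.

\bibitem{brennerfunction} H. Brenner. The Hilbert-Kunz function in graded dimension two. \emph{Comm. Algebra} 35 (2007), 3199--3213.

\bibitem{brennerhein} H. Brenner and G. Hein. Restriction of the cotangent bundle to elliptic curves and Hilbert-Kunz functions. \emph{Manuscripta Math.} 119 (2006), 17--36.

\bibitem{brionkumar} M. Brion and S. Kumar. \emph{Frobenius Splitting Methods in Geometry and Representation Theory}. Birkh\"auser, 2005.

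\bibitem{carvajalyasuda} J. Carvajal-Rojas and T. Yasuda. On the behavior of stringy motives under Galois quasi-\'etale covers. arXiv:2105.05214.

\bibitem{contessa} M. Contessa. On the Hilbert-Kunz function and Koszul homology. \emph{J. Algebra} 175 (1995), 757--766.

\bibitem{cgsz} P. Corvaja, D. Ghioca, T. Scanlon and U. Zannier. The dynamical Mordell-Lang conjecture for endomorphisms of semiabelian varieties defined over fields of positive characteristic. arXiv:1802.05309.

\bibitem{cutkoskysrinivas} S. D. Cutkosky and V. Srinivas. On a problem of Zariski on dimensions of linear systems. \emph{Ann. of Math.} 137 (1993), 531--559.

\bibitem{esnaultmehta} H. Esnault and V. Mehta. Simply connected projective manifolds in characteristic $p>0$ have no nontrivial stratified bundles. \emph{Invent. Math.} 181 (2010), 449--465.

\bibitem{fakhruddin} N. Fakhruddin. Questions on self maps of algebraic varieties. \emph{J. Ramanujan Math. Soc.} 18 (2003), 109--122.

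\bibitem{fakhruddintrivedi} N. Fakhruddin and V. Trivedi. Hilbert-Kunz functions and multiplicities for full flag varieties and elliptic curves. \emph{J. Pure Appl. Algebra} 181 (2003), 23--52.

\bibitem{harawatanabe} N. Hara and K.-i. Watanabe. F-regular and F-pure rings vs.\ log terminal and log canonical singularities. \emph{J. Algebraic Geom.} 11 (2002), 363--392.

\bibitem{hrushovskiml} E. Hrushovski. The Mordell-Lang conjecture for function fields. \emph{J. Amer. Math. Soc.} 9 (1996), 667--690.

\bibitem{hrushovskifrobenius} E. Hrushovski. The elementary theory of the Frobenius automorphisms. arXiv:math/0406514.

\bibitem{hmm} C. Huneke, M. McDermott and P. Monsky. Hilbert-Kunz functions for normal rings. \emph{Math. Res. Lett.} 11 (2004), 539--546.

\bibitem{katz} N. Katz. $p$-adic properties of modular schemes and modular forms. In \emph{Lecture Notes in Math.} 350, Springer, 1973, 69--190.

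\bibitem{kollar} J. Koll\'ar. \emph{Singularities of the Minimal Model Program}. Cambridge University Press, 2013.

\bibitem{kurano} K. Kurano. The singular Riemann-Roch theorem and Hilbert-Kunz functions. \emph{J. Algebra} 304 (2006), 487--499.

\bibitem{langestuhler} H. Lange and U. Stuhler. Vektorb\"undel auf Kurven und Darstellungen der algebraischen Fundamentalgruppe. \emph{Math. Z.} 156 (1977), 73--83.

\bibitem{langer} A. Langer. Intersection theory and Chern classes on normal varieties II. arXiv:2611.21118.

\bibitem{laszlo} Y. Laszlo. A non-trivial family of bundles fixed by the square of Frobenius. \emph{C. R. Acad. Sci. Paris} 333 (2001), 651--656.

\bibitem{laurent} M. Laurent. \'Equations diophantiennes exponentielles. \emph{Invent. Math.} 78 (1984), 299--327.

\bibitem{lech} C. Lech. A note on recurring series. \emph{Ark. Mat.} 2 (1953), 417--421.

\bibitem{leuschkewiegand} G. Leuschke and R. Wiegand. \emph{Cohen-Macaulay Representations}. Amer. Math. Soc., 2012.

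\bibitem{monsky} P. Monsky. The Hilbert-Kunz function. \emph{Math. Ann.} 263 (1983), 43--49.

\bibitem{moosascanlon} R. Moosa and T. Scanlon. $F$-structures and integral points on semiabelian varieties over finite fields. \emph{Amer. J. Math.} 126 (2004), 473--522.

\bibitem{pfisterpopescu} G. Pfister and D. Popescu. Die strenge Approximationseigenschaft lokaler Ringe. \emph{Invent. Math.} 30 (1975), 145--174.

\bibitem{popescu} D. Popescu. General N\'eron desingularization and approximation. \emph{Nagoya Math. J.} 104 (1986), 85--115.

\bibitem{rosenlicht} M. Rosenlicht. A remark on quotient spaces. \emph{An. Acad. Brasil. Ci.} 35 (1963), 487--489.

\bibitem{seibert} G. Seibert. The Hilbert-Kunz function of rings of finite Cohen-Macaulay type. \emph{Arch. Math.} 69 (1997), 286--296.

\bibitem{trivedi} V. Trivedi. Semistability and Hilbert-Kunz multiplicities for curves. \emph{J. Algebra} 284 (2005), 627--644.

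\bibitem{varshavsky} Y. Varshavsky. Intersection of a correspondence with a graph of Frobenius. \emph{J. Algebraic Geom.} 27 (2018), 1--20.

\bibitem{yoshino} Y. Yoshino. \emph{Cohen-Macaulay Modules over Cohen-Macaulay Rings}. Cambridge University Press, 1990.

\end{thebibliography}

\end{document}
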